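# Uniform generic vanishing and equidistribution on all commutative algebraic groups over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a perverse sheaf of complexity $c(M)$ on a connected commutative algebraic group $G$ of dimension $d$ over $\mathbf F_q$. We prove that
$$\sum_\chi \dim H^i_c(G,M\otimes\mathcal L_\chi)\ll c(M)\,q^{d-|i|},$$
and that $M$ has $O(c(M)q^{d-1})$ ramified characters. The constants are uniform as $G$ varies in a family of finite type over $\mathbf Z$. This makes the horizontal equidistribution theorem of Forey, Fresán and Kowalski unconditional for every group, with an error term.

## 1. Introduction

Let $G$ be a connected commutative algebraic group of dimension $d$ over $k=\mathbf F_q$, of characteristic $p\neq\ell$. A character $\chi$ of $G(k)$ gives a rank one $\overline{\mathbf Q}_\ell$-sheaf $\mathcal L_\chi$, and we put $M_\chi=M\otimes\mathcal L_\chi$. Cohomology is taken over $\bar k$, and $h^i,h^i_c$ denote its dimensions. We write $f_!K=f_*K$ when the forget-supports map is an isomorphism.

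We use the terminology of [FFK, Ch. 3]. Let $M$ be perverse.

- $\chi$ is *weakly unramified* for $M$ if $R\Gamma_c(G,M_\chi)=R\Gamma(G,M_\chi)$ and this complex is concentrated in degree $0$.
- $M$ is *negligible* if $H^0(G,M_\chi)=0$ for all but $O(|k'|^{d-1})$ characters of $G(k')$, as $k'$ runs over the finite extensions of $k$.
- Modulo negligible objects, $M$ and $M^\vee=\mathrm{inv}^*DM$ generate a tannakian category $\langle M\rangle$ under convolution. Its objects are represented by perverse sheaves with no negligible subobject or quotient.
- A weakly unramified $\chi$ is *unramified* if $N\mapsto H^0(G,N_\chi)$ is a fibre functor on $\langle M\rangle$.

If $M$ is arithmetically semisimple and pure of weight $0$, it has reductive tannakian groups $\mathbf G^{\rm geo}\subset\mathbf G^{\rm ari}\subset \mathrm{GL}(V)$. Each unramified $\chi$ then gives a conjugacy class $\Theta_\chi$ in a maximal compact subgroup of $\mathbf G^{\rm ari}(\mathbf C)$.

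### Previous results

Forey, Fresán and Kowalski [FFK, Th. 2.3] proved that $M_\chi$ has cohomology in degree $i$ for only $O_{G,M}(|k'|^{d-|i|})$ characters of $G(k')$. They deduced equidistribution over the extensions $k'$ of a fixed field. Zurbuchen [Zu] proved that all but $O_{G,M}(|k'|^{d-1})$ characters are unramified. These constants depend on $M$ in an uncontrolled way, so the results say nothing when the characteristic varies.

The first open problem of [FFK, Ch. 12] asks for constants controlled by Sawin's complexity $c(M)$. The horizontal equidistribution theorem [FFK, Th. 4.19] is conditional on such a bound, which it assumes to be linear in $c(M)$. Uniform results were known in these cases:

- forms of $\mathbf G_m$, by Katz [Ka];
- unipotent groups and geometrically simple abelian varieties [FFK, Rem. 2.4 and 4.20];
- split tori $\mathbf G_m^d$, by Bah and Shuddhodan [BS], with constants that are unspecified functions of $d$ and $c(M)$.

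### New results

Fix a scheme $Z$ of finite type over $\mathbf Z$. Fix a smooth commutative group scheme $\mathcal G\to Z$ with connected fibres of dimension $d$, and an immersion $\mathcal G\subset\mathbf P^n_Z$. A *member* of $\mathcal G$ is its fibre $G$ at a point of $Z(\mathbf F_q)$, for any $q$. One family can contain a single given group, or all reductions of a group over $\mathbf Z[1/N]$, or all tori or all principally polarized abelian varieties of dimension $d$.

In the following statements $G/\mathbf F_q$ is any member of $\mathcal G$, $\chi$ runs over the characters of $G(\mathbf F_q)$, and **$C$ depends only on $\mathcal G\subset \mathbf P^n_Z$**. In particular $C$ is independent of $p$, $q$, $\ell$ and $M$.

**Theorem 1.** *For every perverse sheaf $M$ on $G_{\bar k}$ and every $i\in\mathbf Z$,*
$$\sum_\chi\big(h^i_c(G,M_\chi)+h^i(G,M_\chi)\big)\le C\,c(M)\,q^{d-|i|}.$$

**Theorem 2.** *Let $M$ be a perverse sheaf on $G$. All but at most $C\,c(M)\,q^{d-1}$ characters are unramified for $M$ and weakly unramified for every object of $\langle M\rangle$.*

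**Theorem 3.** *Let $M$ be perverse, arithmetically semisimple and pure of weight $0$. Let $\rho$ be an irreducible representation of $\mathbf G^{\rm ari}$ that is non-trivial on $\mathbf G^{\rm geo}$ and occurs in $(V\oplus V^\vee)^{\otimes w}$. Then*
$$\Big|\frac1{|G(k)|}\sum_{\chi\ \mathrm{unramified}}\operatorname{Tr}\rho(\Theta_\chi)\Big|\le \frac{(C\,c(M))^{w+1}}{\sqrt q}.$$

**Corollary 4.** *Let $G_j/\mathbf F_{q_j}$ be members of $\mathcal G$ with $q_j\to\infty$. Let $M_j$ on $G_j$ be as in Theorem 3, with $c(M_j)=q_j^{o(1)}$. Suppose that $\mathbf G^{\rm geo}_{M_j}=\mathbf G^{\rm ari}_{M_j}$ is conjugate to a fixed $\mathbf G\subset \mathrm{GL}_r$. Then the classes $\Theta_\chi$ become equidistributed, for Haar measure, in the conjugacy classes of a maximal compact subgroup of $\mathbf G(\mathbf C)$.*

**Corollary 5.** *Let $M$ be semiperverse and mixed of weights $\le0$, with trace function $t_M$, and let $i\ge1$. For all but at most $C\,c(M)\,q^{d-i}$ characters,*
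$$\Big|\sum_{x\in G(k)}\chi(x)t_M(x)\Big|\le C\,c(M)\,q^{(i-1)/2}.$$

These results cover all groups, including non-split tori, non-simple abelian varieties, $\mathbf G_m^a\times\mathbf G_a^b$ and non-split extensions. Theorem 2 contains the hypothesis of [FFK, Th. 4.19]. Even for $\mathbf G_m^d$ the results improve on [BS]: the bounds are linear in the complexity, Theorem 1 counts multiplicities, and Corollary 4 lets the complexity grow.

Theorem 1 is sharp in both $q$ and $c(M)$. To see this, take a product $A\times A'$ of abelian varieties with $\dim A=|i|$, and a sum of copies of $\overline{\mathbf Q}_\ell[\dim A]\boxtimes\delta_0$.

The problem in [FFK] also asks for the geometric structure of the exceptional sets. We bound only their size.

### Method

The sum in Theorem 1 is a Betti number of the pullback of $M$ by the Lang isogeny. That pullback is the restriction, to the graph of Frobenius, of a complex on $G\times G$ of complexity $O(c(M))$. Each equation $y=x^q$ of the graph costs one factor $q$, and the weak Lefschetz theorem removes $|i|$ of these equations. Lefschetz arguments for Betti numbers go back to Katz. Roy Choudhury and Shuddhodan [RS] combine one with characteristic cycles to treat multiplication by $m$ on abelian varieties.

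For Theorem 2, we count in §4 the characters that fail three explicit conditions. In §5 we show that these conditions imply unramifiedness. That step follows the localization strategy of Gabber–Loeser [GL] and Zurbuchen [Zu].

## 2. Complexity

Unless stated otherwise, varieties are over an algebraically closed field, and $D(X)=D^b_c(X,\overline{\mathbf Q}_\ell)$. Functors are derived and Tate twists are omitted. The *constituents* of a complex are the Jordan–Hölder factors of its perverse cohomology sheaves. We write $\beta(X,K)=\sum_ih^i_c(X,K)$. ULA means universally locally acyclic.

Let $\mathbf M_m$ be the variety of $(n+1)\times(m+1)$ matrices of maximal rank. A point $a\in \mathbf M_m$ defines a linear map $l_a:\mathbf P^m\to\mathbf P^n$. For $K\in D(\mathbf P^n)$ one sets
$$c(K)=\max_{0\le m\le n}\beta(\mathbf P^m,l_a^*K),$$
where $a$ is a geometric generic point of $\mathbf M_m$. On a locally closed $X\subset\mathbf P^n$, one first extends $K$ by zero. The complexity is invariant under extension of the base field, and $\beta(X,K)\le c(K)$.

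If $K\ne0$, the term with $m=n-\dim\operatorname{Supp}K$ is non-zero. Hence:

**(Q0)** A direct sum decomposition of $K$ has at most $(n+1)c(K)$ non-zero terms.

Call a diagram of embedded varieties *bounded* if it is a geometric fibre of one of finitely many diagrams of quasi-projective schemes over bases of finite type over $\mathbf Z$, these diagrams depending only on $\mathcal G$. Implied constants depend only on $\mathcal G$. On bounded varieties, quantitative sheaf theory gives the following.

**(Q1)** We have $c(K\otimes K')\ll c(K)c(K')$, and $c$ is subadditive in triangles. Verdier duality, and $f^*,f_!,f_*$ for bounded $f$, multiply $c$ by $O(1)$. See [QST, Th. 6.8 and §6.5].

**(Q2)** The complexities of the constituents of $K$ have sum $O(c(K))$. See [QST, Th. 6.15].

**(Q3)** A complex $K$ on an affine space is lisse outside a hypersurface of degree $O(c(K))$.

For (Q3), we may assume by (Q2) that $K$ is simple perverse. If its support is a proper subvariety, that subvariety has degree at most $c(K)$, so it lies in a hypersurface of degree at most $c(K)$. Otherwise the non-lisse locus is a hypersurface, by purity of the branch locus, and [QST, Th. 6.23] bounds its degree.

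The next lemma makes [FFK, Prop. 1.18] uniform in $G$. It carries out an approach suggested in the remark after that proposition.

**Lemma 2.1.** $c(\mathcal L_\chi)\ll1$.

*Proof.* We have $c(\mathcal L_\chi)=\beta(Y,\mathcal L_\chi)$ for some generic linear section $Y$ of $G$. The sum map $\mu:Y\times Y\to G$ is bounded, and $\mu^*\mathcal L_\chi=\mathcal L_\chi\boxtimes\mathcal L_\chi$. By the Künneth formula and (Q1),
$$c(\mathcal L_\chi)^2=\beta(Y\times Y,\mu^*\mathcal L_\chi)\ll c(\mathcal L_\chi).\qquad\square$$

We also use the bounds $(\sqrt q-1)^{2d}\le|G(k)|\le(\sqrt q+1)^{2d}$, which give $|G(k)|\asymp q^d$.

## 3. The graph of Frobenius and Theorem 1

**Lemma 3.1.** *Work over an algebraically closed field containing $\mathbf F_q$.*

*(a) Let $(f,g):X\to\mathbf A^s\times\mathbf A^s$ be bounded. Let $\mathbf 1_\Gamma$ be the constant sheaf on $\Gamma=\{g_1=f_1^q,\dots,g_s=f_s^q\}\subset X$. Then $c(K\otimes\mathbf 1_\Gamma)\ll c(K)q^s$ for $K\in D(X)$.*

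*(b) Let $Y\subset\mathbf P^n$ be bounded and smooth of pure dimension $s$. Let $\gamma(x)=(x,x^{(q)})$, where $x^{(q)}$ is obtained by raising the coordinates to the power $q$. Then $\beta(Y,\gamma^*K)\ll c(K)q^s$ for $K\in D(\mathbf P^n\times\mathbf P^n)$.*

*Proof.* (a) The plane curve $y=x^q$ is isomorphic to $\mathbf A^1$ and meets a generic line in $q$ points. Its constant sheaf therefore has complexity $q$. The sheaf $\mathbf 1_\Gamma$ is the tensor product of the pullbacks of this sheaf by the $s$ maps $(f_i,g_i)$. Apply (Q1).

(b) For each standard affine chart and each choice of $s$ coordinates, consider the open subset of $Y$ on which these coordinates define an étale map to $\mathbf A^s$. These sets are bounded and cover $Y$. By Mayer–Vietoris it suffices to treat an intersection $Y'$ of some of them. Say $(x_1,\dots,x_s)$ is étale on $Y'$.

The image $Y''$ of $Y'$ under $x\mapsto x^{(q)}$ is the conjugate of $Y'$ by an automorphism of the base field. So $Y''$ is also bounded, and it is étale over $\mathbf A^s$ through the same coordinates. Hence
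$$\Gamma=\{(x,y)\in Y'\times Y'':\ y_i=x_i^q\text{ for }i\le s\}$$
is étale and separated over $Y'$. The map $\gamma$ is a section, so its image is open and closed in $\Gamma$. Thus $\beta(Y',\gamma^*K)\le\beta(\Gamma,K)$, and (a) applies. $\square$

**Proof of Theorem 1.** We first arrange that the immersion $u:G\to\mathbf P^n$ is an affine morphism. We may assume that $Z$ is affine. Choose forms $f_0,\dots,f_s$ of one positive degree that cut out the complement of $\mathcal G$ in its closure. Replace $u$ by the composite of $(u,[f_0:\dots:f_s])$ with the Segre embedding. The new immersion is affine, because each $\mathcal G\cap\{f_j\ne0\}$ is affine. By (Q1), complexities change by a bounded factor.

Let $L(x)=\mathrm{Fr}(x)-x$ be the Lang isogeny. It is finite étale, and $L_*\overline{\mathbf Q}_\ell=\bigoplus_\chi\mathcal L_\chi$. So $P=u_!L^*M$ is perverse and
$$H^i(\mathbf P^n,P)=\bigoplus_\chi H^i_c(G,M_\chi).$$
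These groups vanish for $|i|>d$.

Let $0\le i\le d$, and let $\iota:\Lambda\to\mathbf P^n$ be a geometric generic linear subspace of codimension $i$. Its complement is a union of $i$ affine open sets. By Artin vanishing,
$$H^{-i}_c(\mathbf P^n\smallsetminus\Lambda,P)=H^{i}(\mathbf P^n\smallsetminus\Lambda,P)=0.$$
So $H^{-i}(\mathbf P^n,P)$ injects into $H^{-i}(\Lambda,\iota^*P)$, and $H^i(\mathbf P^n,P)$ is a quotient of $H^i(\Lambda,\iota^!P)$.

The evaluation map $\mathbf M_{n-i}\times\mathbf P^{n-i}\to\mathbf P^n$ is smooth, and duality commutes, up to shift, with passage to the generic fibre over $\mathbf M_{n-i}$. Hence $\iota^!P\simeq\iota^*P[-2i]$. With $Y=G\cap\Lambda$, we get
$$h^{\pm i}(\mathbf P^n,P)\le\beta(Y,L^*M).$$

By Bertini's theorem, $Y$ is smooth of dimension $d-i$, and it is bounded. Moreover $L^*M=\gamma^*\delta^*M$, where $\delta(x,y)=y-x$ is bounded. Lemma 3.1(b) gives $\beta(Y,L^*M)\ll c(M)q^{d-i}$.

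This proves the bound for $h^{\pm i}_c$. Applying it to $DM$ gives the bound for $h^{\pm i}$. $\square$

## 4. Counting irregular characters

For a variety $B$ and $K\in D(\mathbf P^n\times B)$, put $E_m(K)=\mathrm{pr}_*\mathrm{ev}^*K$, where
$$\mathbf P^n\times B\xleftarrow{\ \mathrm{ev}\ }\mathbf M_m\times\mathbf P^m\times B\xrightarrow{\ \mathrm{pr}\ }\mathbf M_m\times B .$$
Here $\mathrm{ev}$ is smooth and $\mathrm{pr}$ is proper. When $B$ is a point, $c(K)$ is the largest total dimension of a geometric generic stalk of one of the $E_m(K)$.

### 4.1. The toric direction

Boundary inertia, which appears in the next lemma, is also the main tool of [BS].

**Lemma 4.1.** *Let $X$ be bounded, let $f:\mathbf G_m\times X\to X$ be the projection, and let $K\in D(\mathbf G_m\times X)$. Let $K_\xi$ be the restriction of $K$ to the geometric generic fibre over $\mathbf G_m$. Then*
$$c\big(\mathrm{Cone}(f_!K\to f_*K)\big)\ll c(K_\xi).$$

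*Proof.* After extending $K$ by zero, we may assume that $X=\mathbf P^n$. The cone is $i_0^*j_*K\oplus i_\infty^*j_*K$, where $j,i_0,i_\infty$ come from the inclusions of $\mathbf G_m,0,\infty$ in $\mathbf P^1$.

By smooth and proper base change, $E_m(i_0^*j_*K)=i_0^*j_*E_m(K)$. The geometric generic stalk of this complex is $R\Gamma(I,E)$. Here $E$ is the geometric generic stalk of $E_m(K)$, and $I$ is the inertia group along $\mathbf M_m\times\{0\}$. The group $I$ is an extension of $\mathbf Z_\ell$ by a group of order prime to $\ell$. So $R\Gamma(I,E)$ has total dimension at most $2\dim H^*(E)\le2c(K_\xi)$. The same argument applies at $\infty$. $\square$

The characters of a non-split torus cannot be counted one coordinate at a time. We use the graph of Frobenius instead.

**Proposition 4.2.** *Let $T/k$ be a torus with an isomorphism $T_{\bar k}\simeq\mathbf G_m^t$ under which Frobenius is $x\mapsto\sigma(x^{(q)})$, for a bounded group automorphism $\sigma$. Let $X$ be bounded, let $\pi:T\times X\to X$ be the projection, and let $K\in D(T\times X)$. Then $\pi_!K_\lambda=\pi_*K_\lambda$ for all but $O(c(K)q^{t-1})$ characters $\lambda$ of $T(k)$.*

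*Proof.* Let $N=(L\times\mathrm{id})^*K$, where $L$ is the Lang isogeny of $T$. The cone of $\pi_!N\to\pi_*N$ is the direct sum of the cones for the $K_\lambda$. By (Q0), it suffices to show that it has complexity $O(c(K)q^{t-1})$.

Write $\pi=f_t\circ\dots\circ f_1$, where $f_j$ forgets $x_j$. Put
$$N_j=(f_{j-1}\cdots f_1)_!N,\qquad C_j=\mathrm{Cone}(f_{j!}N_j\to f_{j*}N_j),\qquad r_j=f_t\cdots f_{j+1}.$$
The cone of $\pi_!N\to\pi_*N$ is an iterated extension of the complexes $r_{j*}C_j$. So we fix $j$ and bound $c(r_{j*}C_j)$.

Put $s=t-j$ and
$$Y=\{(x,y)\in\mathbf G_m^t\times\mathbf G_m^t:\ y_i=x_i^q\text{ for }i\le j\},\qquad \delta(x,y)=\sigma(y)/x.$$
Let $R=\mathbf G_m^{2s}$, with coordinates $(x_i,y_i)_{i>j}$. Consider the projections
$$Y\times X\xrightarrow{\ a\ }\mathbf G_m\times R\times X\xrightarrow{\ f\ }R\times X,\tag{1}$$
where the middle $\mathbf G_m$ has coordinate $x_j$. Put $K'=a_!\delta^*K$ and $C'=\mathrm{Cone}(f_!K'\to f_*K')$.

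To obtain $K'_\xi$, we start from $\delta^*K$ on $\mathbf G_m^{2t}\times X$. We restrict it to the fibre $(x_j,y_j)=(\xi,\xi^q)$, which is bounded. We then impose the $j-1$ equations $y_i=x_i^q$ with $i<j$, and push forward by a projection. Lemmas 3.1(a) and 4.1 give
$$c(C')\ll c(K)q^{j-1}.\tag{2}$$

Next we compare $C'$ with $C_j$. Define $z:R\to\mathbf G_m^s$ by $z_i=y_i/x_i^q$, and put $\Gamma=z^{-1}(1)$. The fibre of (1) at $z=1$, with the complex $\delta^*K$, is exactly the diagram that defines $C_j$.

The homomorphism $(\delta,z):Y\to T\times\mathbf G_m^s$ is between tori of equal dimension, and its kernel is $\ker L$. So it is an étale isogeny. Hence $H=\ker(\delta|_Y)$ is finite étale and surjective over $\mathbf G_m^s$ via $z$.

The group $H$ acts on (1) by translations and preserves $\delta$. So, after the base change $H\to\mathbf G_m^s$, the diagram (1) with its complex becomes the product of $H$ with the fibre at $z=1$. The pullback of $C'$ by the étale map $H\times\Gamma\times X\to R\times X$ is therefore $\overline{\mathbf Q}_\ell\boxtimes C_j$. Since $H$ is smooth, it follows that $DC_j\simeq(DC')|_{\Gamma\times X}$ up to shift.

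Thus $r_{j*}C_j=Dr_{j!}DC_j$ is, up to shift, the dual of the compactly supported direct image on $X$ of $DC'\otimes\mathbf 1_{\Gamma\times X}$. By Lemma 3.1(a) and (2),
$$c(r_{j*}C_j)\ll q^sc(C')\ll c(K)q^{t-1}.\qquad\square$$

### 4.2. Local acyclicity

**Lemma 4.3.** *Let $X\times\mathbf A^e$ be bounded and $F\in D(X\times\mathbf A^e)$. There is a non-zero polynomial $h$ on $\mathbf A^e$, of degree $O(c(F))$, such that $F$ is ULA over $\{h\ne0\}$.*

*Proof.* We may assume that $X=\mathbf P^n$. By (Q1) and (Q3), $E_m(F)$ is lisse on an open set
$$O_m=\{P_m(a,b)\ne0\}\subset\mathbf M_m\times\mathbf A^e,$$
where $P_m\neq0$ has degree $O(c(F))$. View $P_m$ as a polynomial in $a$, and let $h_m(b)$ be one of its non-zero coefficients. Put $h=\prod_m h_m$ and $W=\{h\ne0\}$. Every fibre of $O_m$ over $W$ is non-empty.

We use the valuative criterion of [HS, Cor. 3.9 and Th. 4.1]. Let $\operatorname{Spec}\mathcal O\to W$ be a map, where $\mathcal O$ is a rank one valuation ring with algebraically closed fraction field. Let $j$ be the inclusion of the generic fibre. Then
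$$\Phi(F)=\mathrm{Cone}(F_{\mathcal O}\to j_*j^*F_{\mathcal O})$$
is a constructible complex on the special fibre. The criterion says that $F$ is ULA over $W$ if and only if all these complexes vanish.

By smooth and proper base change, $E_m(\Phi(F))=\Phi(E_m(F))$. The right side vanishes on the special fibre of $O_m$, because a lisse complex on a smooth $W$-scheme is ULA. So every $E_m(\Phi(F))$ has zero generic stalk. Thus $c(\Phi(F))=0$, and $\Phi(F)=0$ by (Q0). $\square$

### 4.3. Regular characters

We prove Theorem 2 by noetherian induction on $Z$. So we may assume that $Z$ is integral and replace it by a dense open subset. We may also replace it by a finite radicial surjective cover, which does not change its points in finite fields.

Over the perfect closure of the function field of $Z$, the generic fibre is an extension of an abelian variety by the product of a torus and a connected unipotent group. The unipotent group is a vector group in characteristic $0$. In characteristic $p$ it is isogenous to a product of truncated Witt groups [DG, V.3.6.11]. The torus splits over a finite Galois extension, and torsors under split solvable groups are Zariski locally trivial.

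Spreading out, we may assume that every member $G$ has the following bounded data.

- Over $k$: an exact sequence $0\to T\times U\to G\to A\to0$, with $T$ a torus of dimension $t$, $U$ unipotent of dimension $e$, and $A$ an abelian variety.
- Over $k$: an isogeny $\nu_0:U\to U_0$, where $U_0$ is $\mathbf G_a^e$ or a fixed product of Witt groups in a fixed characteristic.
- Over $\bar k$: a splitting of $T$ as in Proposition 4.2, with $\sigma$ in a fixed finite subgroup of $\mathrm{GL}_t(\mathbf Z)$.
- Over $\bar k$: a finite open cover $(A_\alpha)$ of $A$, with trivializations of torsors $G|_{A_\alpha}\simeq T\times U\times A_\alpha$.

The Serre dual $B_0$ of $U_0$ is $\mathbf A^e$ as a variety. Its $k$-points $b$ index the characters $\psi_b$ of $U_0(k)$, and there is a universal character sheaf $\mathcal L_0$ on $U_0\times B_0$ [FFK, §2.2]. We have $c(\mathcal L_0)\ll1$. Indeed, $\mathcal L_0$ is either $\mathcal L_{\psi(x\cdot b)}$, or a summand of the direct image of $\overline{\mathbf Q}_\ell$ under a fixed finite cover.

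For $K\in D(G)$, define the partial Fourier transforms
$$F_\alpha(K)=\mathrm{pr}_!\big(K|_{T\times U\times A_\alpha}\otimes\nu_0^*\mathcal L_0\big)[e]\ \in\ D(T\times A_\alpha\times B_0),$$
where $\mathrm{pr}$ forgets $U$. We write $\pi$ for any quotient map by $T$.

**Definition.** A character $\chi$ is *regular* for a perverse sheaf $M$ if:

- **(R1)** $H^i_c(G,M_\chi)=0$ for $i\ne0$;
- **(R2)** $\pi_!M_\chi=\pi_*M_\chi$ on $G/T$;
- **(R3)** all $F_\alpha(M_\chi)$ and $\pi_!F_\alpha(M_\chi)$ are ULA over a neighbourhood of $0\in B_0$.

**Proposition 4.4.** *All but $O(c(M)q^{d-1})$ characters are regular for $M$.*

*Proof.* Theorem 1 handles (R1).

On $T\times(U\times A_\alpha)$, the sheaf $\mathcal L_\chi$ is the external product of $\mathcal L_{\chi|T(k)}$ and a lisse sheaf of rank one. So (R2) depends only on $\chi|_{T(k)}$. By Proposition 4.2, it fails for $O(c(M)q^{t-1})$ characters of $T(k)$. Each of these has $O(q^{d-t})$ extensions to $G(k)$.

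Now consider (R3). For each $b\in B_0(k)$, choose a character $\eta_b$ of $G(k)$ that is trivial on $T(k)$ and equals $\psi_b\circ\nu_0$ on $U(k)$. Then $F_\alpha(M_{\chi\eta_b})$ is the translate by $b$ of $F_\alpha(M_\chi)$, tensored with a rank one lisse sheaf from $A_\alpha$.

By Lemma 2.1 and (Q1), both $F_\alpha(M_\chi)$ and $\pi_!F_\alpha(M_\chi)$ have complexity $O(c(M))$. A non-zero polynomial of degree $\Delta$ has at most $\Delta q^{e-1}$ zeros in $k^e$. So Lemma 4.3 shows that, for each $\chi$, the character $\chi\eta_b$ violates (R3) for only $O(c(M)q^{e-1})$ values of $b$. Counting pairs $(\chi,b)$ gives
$$q^e\cdot\#\{\chi\text{ violating (R3)}\}\ll|G(k)|\,c(M)\,q^{e-1}.\qquad\square$$

## 5. Regular characters are unramified

No uniformity is needed in this section.

### 5.1. Two lemmas

We use standard properties of ULA complexes over a smooth base $W$. They are stable under base change, proper direct image, Verdier duality and external products. If $i:W'\to W$ is a smooth closed subvariety of codimension $s$, the Gysin map $i^*K[-2s]\to i^!K$ is an isomorphism for $K$ ULA. In particular, if $K$ is also perverse and pure, so is $i^*K[-s]$.

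**Lemma 5.1.** *Let $f$ be a morphism of varieties over $W$. Suppose that $f_!K=f_*K$, and that $K$ and $f_!K$ are ULA over $W$. Then $f_!i^*K=f_*i^*K$.*

*Proof.* The forget-supports map is the composite
$$f_!i^*K\simeq i^*f_!K\simeq i^*f_*K\to f_*i^*K.$$
The Gysin isomorphisms identify the last arrow with a shift of the isomorphism $i^!f_*K\simeq f_*i^!K$. $\square$

The next lemma is a variant of Zurbuchen's relative propagation theorems [Zu]. We give a direct proof.

**Lemma 5.2.** *Let $\pi:X'\to X$ be a torsor under a split torus. Call $K\in D(X')$ null if $\pi_!K=0$.*

*(a) $K$ is null if and only if $\pi_*K=0$, and if and only if all its constituents are null.*

*(b) If ${}^pH^i(\pi_*K)=0$ or ${}^pH^i(\pi_!K)=0$, then ${}^pH^i(K)$ is null.*

*Proof.* First let $\pi$ be a $\mathbf G_m$-torsor, and let $\mathcal Z$ be any Serre subcategory of $\mathrm{Perv}(X)$. The functors $\pi_*$ and $\pi_!$ have perverse amplitudes $[-1,0]$ and $[0,1]$. They agree on Grothendieck groups [Lau].

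Let $N$ be simple perverse on $X'$. By [BBD, 4.2.6] there are two cases.

- $N=\pi^*N_0[1]$ with $N_0$ simple. Then $\pi_*N$ and $\pi_!N$ have class $0$, and their only constituent is $N_0$.
- $\pi_*N$ and $\pi_!N$ are both perverse.

In both cases the class $[\pi_*N]$ is effective, and $\pi_*N$ and $\pi_!N$ have the same constituents. Hence $[\pi_*P]$ is effective for every perverse $P$. So every constituent of ${}^pH^{-1}\pi_*P$ occurs in ${}^pH^0\pi_*P$, and we may put
$$\mathcal Z'=\{P:\ {}^pH^0\pi_*P\in\mathcal Z\}=\{P:\text{ all constituents of }\pi_*P\text{ lie in }\mathcal Z\}.$$
By the first description, $\mathcal Z'$ is stable under quotients. By the second, it is then also stable under subobjects and extensions. The dual construction with $\pi_!$ gives a Serre subcategory with the same simple objects, hence $\mathcal Z'$ again.

Since the amplitudes have length one, ${}^pH^0\pi_*\,{}^pH^iK$ is a subobject of ${}^pH^i\pi_*K$, and ${}^pH^0\pi_!\,{}^pH^iK$ is a quotient of ${}^pH^i\pi_!K$. So ${}^pH^iK\in\mathcal Z'$ whenever ${}^pH^i\pi_*K$ or ${}^pH^i\pi_!K$ lies in $\mathcal Z$.

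In general, write $\pi$ as a tower of $\mathbf G_m$-torsors and iterate this construction, starting from $\mathcal Z=0$. We obtain a Serre subcategory that is killed by both $\pi_!$ and $\pi_*$, and that contains ${}^pH^iK$ under either hypothesis of (b). Both assertions follow. $\square$

### 5.2. The fibre functor

**Proposition 5.3.** *Let $M$ be perverse and pure of weight $0$, and suppose that the trivial character is regular for $M$. There is a full subcategory $\mathcal E\subset D(G)$ with these properties.*

1. *A complex lies in $\mathcal E$ if and only if its constituents do.*
2. *$\mathcal E$ contains the unit $\delta_0$, $M$ and $M^\vee$, and is stable under the convolution $*_!$.*
3. *The trivial character is weakly unramified for every perverse $K\in\mathcal E$.*
4. *$R\Gamma_c(G,K)=0$ for every negligible perverse $K\in\mathcal E$.*

*Proof.* **Step 1: Fourier transform.** Let $\tau:G\to S=G/U$ be the quotient map. For large $a$, the subgroup $p^aG$ contains $T$ and maps isogenously onto $S$. Let
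$$\nu:G\to U'=G/(p^aG+\ker\nu_0)$$
be the quotient map. Then $(\tau,\nu):G\to S\times U'$ is an isogeny, $\nu$ kills $T$, and $\nu|_U=\theta\circ\nu_0$ for an isogeny $\theta:U_0\to U'$.

Choose a model $B$ of the Serre dual of $U'$ on which the dual map $\theta^\vee:B\to B_0$ is a morphism. Let $\mathcal L$ be the pullback to $G\times B$ of the universal character sheaf. Define
$$\mathfrak F(K)=\tau_!(K\otimes\mathcal L)[e]=\tau_*(K\otimes\mathcal L)[e]\ \in\ D(S\times B).$$
This is the finite direct image by $(\tau,\nu)$, followed by the Fourier transform on $U'$ relative to $S$. So the second equality holds, and $\mathfrak F$ is perverse $t$-exact and preserves purity (see [FFK, §2.2]). It takes $M^\vee$ to $\mathrm{inv}_S^*D\mathfrak F(M)$. It takes $*_!$ to compactly supported convolution on $S$ relative to $B$, shifted by $[-e]$. We denote this operation by $\star$.

Let $W\subset B$ be a sufficiently small open neighbourhood of $0$. Put $F=\mathfrak F(M\oplus M^\vee)|_{S\times W}$, a pure perverse sheaf. Let $\pi:S\times W\to A\times W$ and $\varpi:S\times W\to W$ be the projections. We claim:
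$$\pi_!F=\pi_*F;\qquad F\text{ and }\pi_!F\text{ are ULA over }W;\qquad\varpi_!F\text{ is lisse and perverse.}\tag{3}$$

Taken together, these properties are stable under duality and inversion, so it suffices to check them for $\mathfrak F(M)$. The first follows from (R2) and the equality of the two Fourier transforms on $G$ and on $G/T$.

Over $A_\alpha$, the complex $\mathfrak F(M)$ is the pullback of $F_\alpha(M)$ by $\theta^\vee$, tensored with a rank one lisse sheaf from $A_\alpha\times B$. So the second property follows from (R3).

Since $A$ is proper, $\varpi_!\mathfrak F(M)$ is then lisse on $W$. Its stalk at $0$ is $R\Gamma_c(G,M)[e]$, so it is perverse by (R1). This proves (3).

**Step 2: convolution powers are pure modulo null complexes.** Let $w\ge1$. We have $F^{\star w}=\mu_!F_w$, where $\mu:S^w\times W\to S\times W$ is the sum map and
$$F_w=F^{\boxtimes w}|_{S^w\times W}[-(w-1)e]$$
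is the restriction to the diagonal of $W^w$. By (3), $F_w$ is perverse and pure. Let $\pi_w:S^w\times W\to A^w\times W$ be the projection. By the Künneth formula and Lemma 5.1,
$$\pi_{w!}F_w=\pi_{w*}F_w.$$
This complex is perverse, since $\pi_w$ is affine.

Let $T'$ be the kernel of the sum map $T^w\to T$. Factor $\mu$ as
$$S^w\times W\xrightarrow{\ \mu'\ }(S^w/T')\times W\xrightarrow{\ \mu''\ }S\times W.$$
The map $\mu'$ is affine. The map $\mu''$ is proper, because it is a base change of the sum map $A^w\to A$. The middle term is a $T$-torsor over $A^w\times W$; call its projection $\pi'$. Then $\pi_w=\pi'\mu'$.

Put $K_!=\mu'_!F_w\in{}^pD^{\ge0}$ and $K_*=\mu'_*F_w\in{}^pD^{\le0}$. The image $P$ of ${}^pH^0K_!\to{}^pH^0K_*$ is pure.

The complexes $\pi'_!K_!$ and $\pi'_*K_*$ are perverse. By Lemma 5.2(b), ${}^pH^iK_!$ and ${}^pH^iK_*$ are null for $i\ne0$. Therefore the composite
$$\pi'_!\,{}^pH^0K_!\to\pi'_!P\to\pi'_*P\to\pi'_*\,{}^pH^0K_*\tag{4}$$
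is the isomorphism $\pi_{w!}F_w\to\pi_{w*}F_w$.

It follows that the right exact functor ${}^pH^0\pi'_*$ kills ${}^pH^0K_*/P$. Likewise, the left exact functor ${}^pH^0\pi'_!$ kills the kernel of ${}^pH^0K_!\to P$. By Lemma 5.2(b), this cokernel and this kernel are null. So all three arrows in (4) are isomorphisms.

Put $Q_w=\mu''_*P$. This complex is pure, and $\pi_!Q_w=\pi_*Q_w$. The maps $K_!\leftarrow{}^pH^0K_!\to P$ link $F^{\star w}$ to $Q_w$ by morphisms with null cones. In particular,
$$\varpi_!Q_w\simeq(\varpi_!F)^{\otimes w}[-(w-1)e]$$
is lisse and perverse.

By the decomposition theorem, $Q_w$ is a direct sum of shifts of simple perverse sheaves $N$. For each of them, $\pi_!N=\pi_*N$ is perverse, and a shift of it is a summand of the pure complex $\pi_!Q_w$. Also $\varpi_!N$ is lisse and lies in a single perverse degree. If $\varpi_!N\neq0$, the relative hard Lefschetz theorem [BBD, 5.4.10] for $A\times W\to W$ forces this degree to be $0$. Thus
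$$\varpi_!N=\varpi_*N\ \text{ is lisse and perverse.}\tag{5}$$
Property (5) also holds for null $N$, by Lemma 5.2(a), and for the unit $Q_0$ of $\star$.

**Step 3: the category $\mathcal E$.** Let $\mathcal C\subset D(S\times W)$ consist of the complexes each of whose constituents is null or occurs in some $Q_w$, $w\ge0$. By Step 2 and Lemma 5.2(a), $\mathcal C$ is the thick subcategory generated by the null complexes and the $F^{\star w}$. The null complexes form an ideal for $\star$, because $\pi_!$ commutes with convolution. Hence $\mathcal C$ is stable under $\star$.

Put
$$\mathcal E=\{K\in D(G):\ \mathfrak F(K)|_{S\times W}\in\mathcal C\}.$$
Properties 1 and 2 follow from Step 1.

Let $K\in\mathcal E$ be perverse. By (5), the two direct images of $K\otimes\mathcal L$ along $G\times W\to W$ agree and form a lisse sheaf in degree $0$. The complex $K\otimes\mathcal L$ is ULA over $W$. By Lemma 5.1, for every closed point $b\in W$,
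$$R\Gamma_c(G,K\otimes\mathcal L_b)=R\Gamma(G,K\otimes\mathcal L_b).$$
This complex lies in degree $0$, and its dimension $r$ is independent of $b$. Taking $b=0$ gives property 3.

Suppose in addition that $K$ is negligible. For finite extensions $k'/k$, consider the sheaves $\tau^*\mathcal L_\eta\otimes\mathcal L_b$, where $\eta$ is a character of $S(k')$ and $b\in W(k')$. Since $(\tau,\nu)$ is an isogeny, they account for $\gg_{G,W}|k'|^d$ characters of $G(k')$ when $k'$ is large. By negligibility and Theorem 1, the twist of $K$ by one of them has no cohomology.

The Euler characteristic of a complex on the semiabelian variety $S$ is unchanged by twisting with $\mathcal L_\eta$ (a result of Deligne; see [FFK, Prop. 3.22]). Applying this to $\tau_*(K\otimes\mathcal L_b)$ gives $r=0$. This is property 4. $\square$

**Proof of Theorem 2.** By Lafforgue's theorem ([Laf, §VII], with [De, §1]), every arithmetic Jordan–Hölder factor of $M$ becomes pure of weight $0$ after a geometrically trivial twist. Let $M'$ be the direct sum of these twists. It has the same geometric constituents as $M$, and $c(M')\ll c(M)$ by (Q2). By Proposition 4.4, it suffices to prove the conclusion for each $\chi$ that is regular for $M'$.

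Twisting by $\chi$ is a tensor autoequivalence, so we may assume that $\chi=1$. Take the category $\mathcal E$ that Proposition 5.3 attaches to $M'$. It contains $M$ and $M^\vee$ by property 1. It therefore contains every object of $\langle M\rangle$, and the trivial character is weakly unramified for all of these.

By the Künneth formula, $R\Gamma_c$ is a symmetric monoidal functor on $(\mathcal E,*_!)$. It is $t$-exact by property 3, and it kills negligible objects by property 4. So it induces an exact tensor functor on the quotient of $\mathcal E\cap\mathrm{Perv}(G)$ by its negligible objects.

This quotient contains $\langle M\rangle$ as a full tensor subcategory. There the functor is $N\mapsto H^0(G,N)$, by property 3. An exact tensor functor from a tannakian category to vector spaces is faithful, so it is a fibre functor. $\square$

## 6. Equidistribution and exponential sums

Write $S(N,\chi)=\sum_{x\in G(k)}\chi(x)t_N(x)$. If $N$ has weights $\le0$, the trace formula and Deligne's Riemann hypothesis give
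$$|S(N,\chi)|\le\sum_i h^i_c(G,N_\chi)\,q^{i/2}.\tag{6}$$
By Lemma 2.1 and (Q1), $\beta(G,N_\chi)\ll c(N)$ for every character, over every finite extension of $k$.

**Proof of Theorem 3.** Let $N$ be the object corresponding to $\rho$. It is arithmetically simple and pure of weight $0$ [FFK, §3.8]. It is a subquotient of ${}^pH^0\big((M\oplus M^\vee)^{*_!w}\big)$. By (Q1) and (Q2),
$$c(N)\le(C_1c(M))^w,$$
where $C_1$ depends only on $\mathcal G$. Also $\dim\rho\ll c(N)$, because $\dim\rho=h^0_c(G,N_\chi)$ for generic $\chi$.

Since $\rho$ is non-trivial on $\mathbf G^{\rm geo}$, the simple perverse sheaf $N$ is not supported at $0$. Its stalk at $0$ therefore lies in negative degrees, and so has weights $\le-1$. That stalk has total dimension $O(c(N))$ by (Q1). By orthogonality of characters,
$$\frac1{|G(k)|}\sum_\chi S(N,\chi)=t_N(0)\ll c(N)q^{-1/2}.\tag{7}$$

Let $\mathcal B$ be the exceptional set of Theorem 2. For $\chi\notin\mathcal B$ we have $\operatorname{Tr}\rho(\Theta_\chi)=S(N,\chi)$. By (6),
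$$\Big|\sum_{\chi\ \rm unramified}\operatorname{Tr}\rho(\Theta_\chi)-\sum_\chi S(N,\chi)\Big|\le\sum_{\chi\in\mathcal B}\big(\dim\rho+h^0_c(G,N_\chi)\big)+\sum_{i\ne0}q^{i/2}\sum_\chi h^i_c(G,N_\chi).$$
The first sum on the right is $O(c(M)c(N)q^{d-1})$, by Theorem 2. The second is $O(c(N)q^{d-1/2})$, by Theorem 1. Dividing by $|G(k)|\asymp q^d$ and using (7) proves the theorem. $\square$

**Proof of Corollary 4.** By Theorem 2, the proportion of unramified characters tends to $1$. Every non-trivial irreducible representation of $\mathbf G$ occurs in some $(V\oplus V^\vee)^{\otimes w}$, with $w$ independent of $j$. By Theorem 3, its Weyl average is at most $q_j^{-1/2+o(1)}$ in absolute value. The Weyl criterion gives the result. $\square$

**Proof of Corollary 5.** Since $M$ is semiperverse, $H^j_c(G,M_\chi)$ has a filtration by subquotients of the groups $H^{j+a}_c(G,({}^pH^{-a}M)_\chi)$ with $a\ge0$. By Theorem 1 and (Q2), only $O(c(M)q^{d-i})$ characters have $H^j_c(G,M_\chi)\ne0$ for some $j\ge i$. For the other characters, apply (6). $\square$
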